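\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin={2.8cm,3.2cm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\nr}[1]{\left\Vert #1\right\Vert}
\newcommand{\ps}[1]{\left\langle #1\right\rangle}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Nnr}{\mathcal{N}_{\mathrm{nr}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Instability index of radial excited states]
{Instability index of radial excited states for nonlinear Schr\"odinger and Klein--Gordon equations}
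\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Nonlinear Schr\"odinger equation, nonlinear Klein--Gordon equation, excited states, symmetry breaking, instability index}

\begin{abstract}
We determine, up to multiplicative constants, the number of unstable modes of the radial standing waves with $k\geq1$ nodes of the focusing Schr\"odinger and Klein--Gordon equations with a power nonlinearity. In every dimension $d\geq2$, for every energy-subcritical power and every frequency, this number lies between $ck^d$ and $Ck^d$. The lower bound is achieved by non-radial modes whose growth rates are real and bounded below independently of $k$. In particular, no radial excited state is linearly stable, and for the Schr\"odinger equation none is orbitally stable. The proof compares the Morse indices of the two operators which make up the linearization. It rests on a Wronskian identity involving the ground state and on an estimate for gaps in the spectrum of a weighted eigenvalue problem.
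\end{abstract}

\maketitle

\section{Introduction}

This work is concerned with the instability of sign-changing standing waves of the nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\psi_t+\Delta\psi+|\psi|^{p-1}\psi=0
\end{equation}
and of the nonlinear Klein--Gordon equation
\begin{equation}\label{kg}
\psi_{tt}-\Delta\psi+m^2\psi-|\psi|^{p-1}\psi=0,
\end{equation}
where $\psi:\R\times\R^d\to\mathbb{C}$. We assume throughout that
\begin{equation}\label{range}
d\geq2,\qquad \ep:=p-1>0,\qquad (d-2)\ep<4 .
\end{equation}
We consider solutions $e^{i\omega t}\f(x)$, with $\omega>0$ for \eqref{nls} and $|\omega|<m$ for \eqref{kg}. After a scaling we may suppose that $\omega=1$ in the first case, and that $m^2-\omega^2=1$, with $\omega\in\R$ arbitrary, in the second. In both cases the profile solves
\begin{equation}\label{stat}
-\Delta\f+\f-|\f|^{p-1}\f=0,\qquad \f\in H^1(\R^d)\setminus\{0\}.
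\end{equation}
A radial solution of \eqref{stat} is real up to a constant phase, and we shall take it real. There is exactly one positive radial solution, the \emph{ground state} $Q$ \cite{Strauss,BL,Kwong}. For each $k\geq1$ there is also a radial solution with exactly $k$ zeros, or \emph{nodes}, in $r=|x|>0$ \cite{JK}. We call these solutions \emph{radial excited states}. Their uniqueness for $d\geq3$ was proved by Tang \cite{Tang}, but will not be needed.

The stability of the ground state has been understood since the 1980s. For \eqref{nls} it is orbitally stable if $p<1+4/d$, by Cazenave and Lions \cite{CL}, and unstable otherwise, by Berestycki and Cazenave \cite{BC} and Weinstein \cite{Weinstein}. For \eqref{kg}, the answer also depends on the frequency; see Shatah \cite{Shatah} and Shatah and Strauss \cite{SS}.

Excited states are conjectured to be unstable; see C\^ote and Le~Coz \cite{CLC}, and also Chang, Gustafson, Nakanishi and Tsai \cite[Sec.~4]{CGNT}. For $p>1+4/d$, the linear instability of the radial excited states of \eqref{nls} was established by Grillakis \cite{G88} and Jones \cite{Jones}, by means of radial perturbations. Georgiev and Ohta \cite{GO} later showed that linear instability implies orbital instability. For $p<1+4/d$, the results we know of either treat other solutions, such as the planar vortices of large degree studied by Mizumachi \cite{Miz}, or depend on spectral hypotheses which have not been checked for \eqref{stat}; see \cite{G90,KPS}. The problem of estimating the number of eigenvalues of the linearization when $d\geq2$ is raised in \cite{CGNT}.

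We shall prove that, under the sole assumption \eqref{range}, a radial excited state with $k$ nodes has at least $ck^d$ and at most $Ck^d$ unstable modes, for both equations (Theorem~\ref{main}). This settles the conjecture for radial states of \eqref{nls} in all dimensions. The modes we construct break the radial symmetry, so that for $p>1+4/d$ they come in addition to those of Grillakis and Jones.

Let us introduce the linearized problem. Given a radial solution $\f$, we set
\[
A=1-\Delta,\qquad V=|\f|^{p-1},\qquad L^+=A-pV,\qquad L^-=A-V .
\]
If $\psi=e^{i\omega t}(\f+v+iw)$, then to first order
\begin{equation}\label{lin-nls}
v_t=L^-w,\qquad w_t=-L^+v
\end{equation}
in the case of \eqref{nls}, and
\begin{equation}\label{lin-kg}
v_{tt}-2\omega w_t+L^+v=0,\qquad w_{tt}+2\omega v_t+L^-w=0
\end{equation}
in the case of \eqref{kg}. We denote by $X$ the subspace of $H^1(\R^d,\R)$ orthogonal to all radial functions.

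\begin{definition}
The \emph{instability index} $\Nc(\f)$ is the total algebraic multiplicity of the eigenvalues with positive real part of the generator of \eqref{lin-nls} on $L^2\times L^2$, or of \eqref{lin-kg} on $(H^1\times L^2)^2$. The standing wave is \emph{linearly unstable} if $\Nc(\f)\geq1$. For $s_0>0$, we denote by $\Nnr(\f,s_0)$ the number of linearly independent solutions of the form $e^{st}(v,w)$, with $s\geq s_0$ real and $v,w\in X\cap H^2$.
\end{definition}

\begin{definition}
The standing wave $e^{it}\f$ of \eqref{nls} is \emph{orbitally stable} if, for each $\eta>0$, every solution whose initial datum is close enough to $\f$ in $H^1$ exists for all $t\geq0$ and satisfies
\[
\sup_{t\geq0}\ \inf_{\theta\in\R,\ y\in\R^d}\nr{\psi(t)-e^{i\theta}\f(\cdot+y)}_{H^1}<\eta .
\]
It is called \emph{orbitally unstable} if this fails.
\end{definition}

Morse indices also play a central role in the analysis by Csobo, Genoud, Ohta and Royer \cite{CGOR} of a one-dimensional Klein--Gordon equation with delta potentials. They reduce the Hessian of the action to the two scalar operators $L^\pm$, and count negative eigenvalues by following the operators along a one-parameter family. An extra negative direction of $L^+$, invisible in the radial class, then causes linear instability even when the slope condition is favourable. We shall find a similar mechanism in the excited states of \eqref{stat}. We consider the family $A-\lambda V$, which joins $L^-$ to $L^+$ as $\lambda$ goes from $1$ to $p$. It has a kernel when $\lambda$ is an eigenvalue of
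\begin{equation}\label{pencil}
Af=\lambda Vf,\qquad f\in H^1 .
\end{equation}
The symmetries provide the eigenvalues $\lambda=1$, with $f=\f$, and $\lambda=p$, with $f=\partial_j\f$. In Section~\ref{ham.sec} we show that every eigenvalue strictly between these two produces an unstable mode. This is a quantitative form of the criterion of Grillakis and Jones.

The main difficulty is to find one such eigenvalue for each excited state, whose shape is not known, while the ground state has none. In Section~\ref{ode.sec} we show that a weighted Wronskian of $\f$ and $Q$ solves a linear equation which differs from $L^+f=0$ by a potential depending on $Q$ alone, and we estimate this potential. Combinations of $\f$ and $\f'$ with variable coefficients are a familiar tool in uniqueness proofs; compare \cite{Kwong,SW}. In Section~\ref{spec.sec} we multiply the Wronskian by plane waves in dimension $d+2$, and conclude that $(1,p)$ cannot be a spectral gap. This step is in the spirit of the universal gap inequalities of Payne, P\'olya and Weinberger \cite{PPW} and of Harrell and Stubbe \cite{HS}. Finally, when $k$ is large, the outer shells of $\f$ are almost flat. The transverse instability of one-dimensional waves, which goes back to Zakharov and Rubenchik \cite{ZR}, then supplies of the order of $k^d$ eigenvalues.

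The resulting picture for the radial standing waves of \eqref{nls} is summarized below.
\[
\begin{array}{|c|c|c|}
\hline
 & p<1+4/d & p\geq1+4/d\\
\hline
k=0 & \text{orbitally stable \cite{CL}} & \text{orbitally unstable \cite{BC,Weinstein}}\\
\hline
k\geq1 & \text{orbitally unstable},\ \ \Nnr\asymp\Nc\asymp k^d & \text{orbitally unstable},\ \ \Nnr\asymp\Nc\asymp k^d\\
\hline
\end{array}
\]

\section{Hamiltonian structure and unstable modes}\label{ham.sec}

In this section we bound the number of unstable modes, from below and from above, in terms of the eigenvalues of \eqref{pencil}. From now on, $c$ and $C$ are positive constants depending only on $d$ and $p$, unless otherwise stated.

We recall some standard facts \cite{Strauss,BL}. A radial solution $\f$ is of class $C^2$, it has finitely many nodes, and $|\f|+|\f'|=O(e^{-\theta r})$ for every $\theta<1$. By the Pohozaev identities,
\begin{equation}\label{poho}
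\nr{\nabla\f}_{L^2}^2\ \text{ and }\ \nr{\f}_{L^{p+1}}^{p+1}\ \text{ are positive multiples of }\ \nr{\f}_{L^2}^2,
\end{equation}
with factors depending only on $d$ and $p$. By the Sobolev inequality, $\nr{\f}_{L^2}\geq c$.

We equip $H^1$ with the inner product $\ps{Af,g}$, where $\ps{\cdot,\cdot}$ is the $L^2$ pairing. The operator $K=A^{-1}V$ is then compact, selfadjoint and positive, and it leaves $X$ invariant. Its eigenvalues are the reciprocals of those of \eqref{pencil}, and
\[
L^+=A(1-pK),\qquad L^-=A(1-K).
\]
For $0<\delta<\ep/2$, we let $n_\delta(\f)$ be the number of eigenvalues of \eqref{pencil} in $[1+\delta,p-\delta]$ with eigenfunctions in $X$, counted with multiplicities.

\begin{proposition}\label{lower}
There is $s_0>0$, depending only on $\delta$, $p$ and $\omega$, such that $\Nnr(\f,s_0)\geq n_\delta(\f)$.
\end{proposition}

\begin{proof}
For $s>0$, put $(\alpha_s,\beta_s)=(0,s)$ in the case of \eqref{lin-nls}, and $(\alpha_s,\beta_s)=(s^2,-2\omega s)$ in the case of \eqref{lin-kg}. Since $V$ is radial and bounded, a pair $(v,w)\in X\times X$ belongs to $H^2\times H^2$ and gives a solution $e^{st}(v,w)$ exactly when it is a critical point on $X\times X$ of
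\[
T_s(v,w)=\ps{(L^++\alpha_s)v,v}+2\beta_s\ps{v,w}-\ps{(L^-+\alpha_s)w,w}.
\]
Let $E$ and $F$ be spanned by the eigenfunctions in $X$ with $\lambda<1+\delta$ and $\lambda\leq p-\delta$, respectively. Let $E^\perp$ be the orthogonal complement of $E$ in $X$. Then $\dim F=\dim E+n_\delta(\f)$, and
\begin{equation}\label{signs}
\ps{L^+v,v}\leq-\frac\delta p\nr{v}_{H^1}^2\quad(v\in F),\qquad
\ps{L^-w,w}\geq\frac\delta p\nr{w}_{H^1}^2\quad(w\in E^\perp).
\end{equation}
Thus $T_s$ is uniformly concave in the directions of $\{0\}\times E^\perp$, and
\[
t_s(v,w_1)=\max_{w_2\in E^\perp}T_s(v,w_1+w_2)
\]
is a bounded quadratic form on $X\times E$, norm continuous in $s$. Adding the maximizer $w_2$ to $w_1$ maps the kernel of $t_s$ injectively to critical points of $T_s$. Moreover $t_s(v,w_1)\geq T_s(v,w_1)$, and the right-hand side is at least $\nr{v}_{H^1}^2+\nr{w_1}_{H^1}^2$ plus a compact form. Hence the operator representing $t_s$ has no essential spectrum below $1$. Its min-max values $\sigma_1(s)\leq\sigma_2(s)\leq\dots$ are continuous in $s$, and those below $1$ are eigenvalues.

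For $v\in F$, \eqref{signs} gives
\[
t_s(v,0)\leq\Big(-\frac\delta p+\alpha_s+\frac p\delta\beta_s^2\Big)\nr{v}_{H^1}^2 .
\]
Choose $s_0$ so small that the bracket is negative at $s=s_0$. Then $\sigma_j(s_0)<0$ for $j\leq\dim F$.

Now let $s$ be large, and let $P$ be the orthogonal projection on $E$. In the case of \eqref{lin-nls},
\[
t_s(v,Pv)\geq T_s(v,v)=\int(2s-\ep V)v^2\diff x\geq0 .
\]
In the case of \eqref{lin-kg}, $t_s(v,0)\geq\ps{(L^++s^2)v,v}\geq0$. In either case $t_s$ is non-negative on a subspace of codimension $\dim E$, so that $\sigma_j(s)\geq0$ for $j>\dim E$.

Each of the $n_\delta(\f)$ functions $\sigma_j$ with $\dim E<j\leq\dim F$ therefore vanishes at some $s_j>s_0$. If several $s_j$ coincide, the kernel of $t_{s_j}$ has at least the corresponding dimension.
\end{proof}

The first step of the next proof is classical; see \cite{GSS2}.

\begin{proposition}\label{upper}
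We have $\Nc(\f)\leq C\nr{\f}_{L^2}^2$.
\end{proposition}

\begin{proof}
Let $n$ be the number of non-positive eigenvalues of $L^+$. The Hermitian form $\ps{L^+v,v}+\ps{L^-w,w}$ is conserved by \eqref{lin-nls}. With $\nr{v_t}_{L^2}^2+\nr{w_t}_{L^2}^2$ added, it is conserved by \eqref{lin-kg}. As $L^-\geq L^+$, the form is positive definite on a subspace of codimension $2n$. It vanishes on any finite sum of generalized eigenspaces with $\Re s>0$, since the corresponding solutions tend to zero as $t\to-\infty$. Hence $\Nc(\f)\leq2n$.

Now $n$ is the number of eigenvalues $E_j\leq-1$ of $-\Delta-pV$. By \eqref{range}, the number $\varrho=\frac{p+1}{p-1}-\frac d2$ is positive. The Lieb--Thirring inequality \cite{LT} gives
\[
n\leq\sum_{E_j<0}|E_j|^\varrho\leq C\int V^{\varrho+d/2}\diff x=C\nr{\f}_{L^{p+1}}^{p+1},
\]
and we conclude by \eqref{poho}.
\end{proof}

We end this section by separating variables. Let $Y$ be a spherical harmonic of degree $\ell\geq1$. For $f=r^{-(d-1)/2}g(r)Y(x/r)$, problem \eqref{pencil} becomes
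\begin{equation}\label{sector}
-g''+g+\frac{\nu_\ell^2-1/4}{r^2}\,g=\lambda Vg,\qquad g\in H^1_0(0,\infty),\qquad \nu_\ell=\ell+\frac d2-1 .
\end{equation}
The same problem is obtained from the harmonics of degree $\ell-1$ in dimension
\[
D:=d+2 .
\]
This proves the following lemma.

\begin{lemma}\label{shift}
A number $\lambda$ is an eigenvalue of \eqref{pencil} with an eigenfunction in $X$ if and only if $Af=\lambda V(|x|)f$ has a non-zero solution in $H^1(\R^D)$.
\end{lemma}

\section{Comparison with the ground state}\label{ode.sec}

In this section we associate with each radial excited state a solution of an auxiliary linear equation on $\R^D$, and we estimate the potential in that equation.

The ground state is smooth, with $Q''(0)<0$ and $Q'<0$ for $r>0$. The function $y=-Q'/Q$ tends to $1$ at infinity. Since $y'=y^2-(d-1)y/r-1+Q^\ep$, we also have $y'\to0$. We set
\[
b=Q^{-\ep/2},\qquad a=yb=\frac2\ep\,b',\qquad \mu=1+\frac\ep4,
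\]
and we define a smooth even function $U$ by
\begin{equation}\label{defU}
\ep(\mu+U)\,b=\Big(1+\frac4\ep\Big)b''-\frac{d-1}r\,b' .
\end{equation}
We write $\Delta_1f=f''+\frac{d-1}rf'-\frac{d-1}{r^2}f$.

\begin{lemma}\label{wronskian}
We have
\begin{equation}\label{eq-a}
\Delta_1a=\ep\Big(U+\frac\ep4\Big)a .
\end{equation}
If $\f$ is a radial excited state, then $z=(b\f'+a\f)/r$ is a non-zero element of $H^1(\R^D)$, and
\begin{equation}\label{eq-z}
(A+\ep\mu+\ep U)z=pVz\quad\text{in }\R^D .
\end{equation}
\end{lemma}

\begin{proof}
Let $\f$ be any radial solution, and put $L_1=-\Delta_1+1-pV$. Differentiating \eqref{stat} gives $L_1\f'=0$. Using \eqref{stat} again and $2b'=\ep a$, we find
\begin{align*}
L_1(b\f')&=\Big(\frac{d-1}rb'-b''\Big)\f'-\ep a\f+\ep aV\f,\\
L_1(a\f)&=-2a'\f'-(\Delta_1a)\f-\ep aV\f .
\end{align*}
By \eqref{defU}, the function $\zeta=b\f'+a\f$ thus satisfies
\begin{equation}\label{eq-zeta}
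L_1\zeta=-\ep(\mu+U)\,b\f'-(\ep a+\Delta_1a)\f .
\end{equation}
For $\f=Q$ we have $\zeta=0$, that is, $bQ'=-aQ$. Then \eqref{eq-zeta} yields $\ep a+\Delta_1a=\ep(\mu+U)a$, which is \eqref{eq-a}. Inserting this into \eqref{eq-zeta} for a general $\f$, we obtain $L_1\zeta=-\ep(\mu+U)\zeta$. This is \eqref{eq-z} for $r>0$.

Near the origin, $z$ is bounded and $z'=O(1/r)$. Since $D\geq4$, it follows that $z\in H^1_{\mathrm{loc}}(\R^D)$ and that \eqref{eq-z} holds weakly across the origin. Next, $\zeta=Q^{-1-\ep/2}W$, where $W=Q\f'-Q'\f$ satisfies
\[
(r^{d-1}W)'=r^{d-1}(Q^\ep-V)Q\f .
\]
Hence $W$ and $W'$ are $O(e^{-\theta r})$ for every $\theta<2+\ep$. As $y\to1$, we deduce that $\zeta$ and $\zeta'$ are $O(e^{-r})$. Finally, $W=Q^2(\f/Q)'$ is not identically zero, because $\f$ changes sign.
\end{proof}

\begin{lemma}\label{boundU}
Suppose that $(d-1)\ep<4$, and let
\[
Z=\frac{(2+\ep)(d-1)}4,\qquad r_0=\frac2\ep-\frac{d-1}2>0 .
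\]
Then $0\leq U(r)\leq Z/(r+r_0)$ for all $r\geq0$.
\end{lemma}

\begin{proof}
\noindent$\bullet$\quad We first derive a system for $U$. The function $G=a/r$ is smooth, even and positive, so $\Lambda=G'/(\ep rG)$ is smooth on $[0,\infty)$. Equation \eqref{eq-a} reads
\begin{equation}\label{eq-G}
G''+\frac{D-1}rG'=\ep\Big(U+\frac\ep4\Big)G,
\end{equation}
or equivalently
\begin{equation}\label{riccati}
r\Lambda'+D\Lambda+\ep r^2\Lambda^2=U+\frac\ep4 .
\end{equation}
On the other hand, \eqref{defU} can be written as
\begin{equation}\label{defU2}
\ep(\mu+U)\,b=2\mu a'-\frac{\ep(d-1)}2\,G .
\end{equation}
We differentiate this and use $a''=\ep(U+\ep/4)a-(d-1)G'$ and $G'=\ep\Lambda a$. The result is
\begin{equation}\label{eq-U}
U'=2y\,(U-2Z\Lambda).
\end{equation}
Substituting $a'=G(1+\ep r^2\Lambda)$ and $G/b=y/r$ into \eqref{defU2}, we also get
\begin{equation}\label{eq-Xi}
\Xi:=U-2\mu\,ry\Lambda=\frac{4-(d-2)\ep}{2\ep}\,\frac yr-\mu .
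\end{equation}
The logarithmic derivative of $y/r=G/b$ is $\ep(r\Lambda-y/2)$. This has two consequences. First,
\begin{equation}\label{Xi-dec}
\Xi'(r)<0\quad\text{whenever } r>0\text{ and }\Lambda(r)\leq0 .
\end{equation}
Second, $r\Lambda\to1/2$ at infinity, and so $U\to0$ by \eqref{eq-Xi}.

\smallskip\noindent$\bullet$\quad Suppose that $U$ takes a negative value, and let $r_1=\inf\{r\geq0:U(r)<0\}$. If $U(0)<0$, then $r_1=0$ and $\Xi(0)=U(0)<0$. Otherwise $U\geq0$ on $[0,r_1]$ and $U(r_1)=0$. In that case $\Lambda(r_1)>0$, by \eqref{eq-G} if $r_1>0$ and by \eqref{riccati} if $r_1=0$, so that $U'<0$ just after $r_1$ by \eqref{eq-U}. In all cases, $U$ and $\Xi$ are both negative just after $r_1$.

Assume that one of them vanishes at a first point $r_2>r_1$. If $\Xi(r_2)=0$, then $\Lambda(r_2)\leq0$ because $U(r_2)\leq0$, and \eqref{Xi-dec} gives $\Xi'(r_2)<0$. If $\Xi(r_2)<0$ and $U(r_2)=0$, then $\Lambda(r_2)>0$, and \eqref{eq-U} gives $U'(r_2)<0$. Both are impossible for a function which reaches zero from below. Hence $U<0$ on $(r_1,\infty)$. But $\Lambda>0$ for large $r$, so $U$ is eventually negative and decreasing. This contradicts $U\to0$, and proves that $U\geq0$.

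\smallskip\noindent$\bullet$\quad Suppose that $M:=\sup_{r\geq0}\big(U-Z/(r+r_0)\big)$ is positive. Let $\Lambda_0=1/(2(r+r_0))$. Since $D-2Z=1+\ep r_0$, a computation gives
\[
r\Lambda_0'+D\Lambda_0+\ep r^2\Lambda_0^2-\frac Z{r+r_0}-\frac\ep4=\frac{r_0(2+\ep r_0)}{4(r+r_0)^2}>0 .
\]
Therefore $\bar\Lambda=\Lambda_0+M/D$ satisfies $r\bar\Lambda'+D\bar\Lambda+\ep r^2\bar\Lambda^2>U+\ep/4$. Comparing with \eqref{riccati}, we see that $\Lambda(0)<\bar\Lambda(0)$, and that $\Lambda'<\bar\Lambda'$ at any point of contact. Thus $\Lambda<\bar\Lambda$ everywhere. By \eqref{eq-U}, $(Q^2U)'=2Z\Lambda\,(Q^2)'$. As $Q$ and $\bar\Lambda$ are decreasing,
\[
U(r)=\frac{2Z}{Q(r)^2}\int_r^\infty\Lambda(\rho)\,\big(-Q^2\big)'(\rho)\diff\rho\leq2Z\bar\Lambda(r)=\frac Z{r+r_0}+\frac{2Z}DM .
\]
Hence $M\leq2ZM/D$, which is absurd since $2Z<D$.
\end{proof}

\begin{corollary}\label{formU}
Suppose that $(d-1)\ep<4$, and let
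\begin{equation}\label{defgamma}
\Theta=4+\ep(d+3),\qquad \gamma=\frac{\ep(2+\ep)(d-1)}{2\Theta}.
\end{equation}
Then $\ps{A^{-1}Uf,Uf}\leq\gamma\ps{Uf,f}$ for all $f\in L^2(\R^D)$.
\end{corollary}

\begin{proof}
Expanding $\nr{\nabla f+fx/r}_{L^2}^2\geq0$ shows that $(D-1)/r\leq A$ in the sense of forms on $\R^D$. We also have $1\leq A$. With $\theta=(D-1)/(D-1+r_0)$, it follows that
\[
0\leq U\leq\frac Z{r+r_0}\leq Z\Big(\frac{\theta^2}r+\frac{(1-\theta)^2}{r_0}\Big)\leq\frac Z{D-1+r_0}\,A=\gamma A .
\]
Thus $\nr{U^{1/2}A^{-1/2}}^2\leq\gamma$. Taking adjoints, $U^{1/2}A^{-1}U^{1/2}\leq\gamma$, which we apply to $U^{1/2}f$.
\end{proof}

\section{Instability of excited states}\label{spec.sec}

We can now estimate $n_\delta(\f)$. We first produce one eigenvalue in $(1,p)$ for every radial excited state, and then many of them when the number of nodes is large.

\subsection{Spectral analysis}

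We need two elementary inequalities. For $\kappa>0$ and $q\geq0$, let
\begin{equation}\label{defh}
h=\frac{4\kappa q}{D(1+q)},\qquad \Omega=1+q+\kappa-h .
\end{equation}
Since $D\geq4$, we have $\Omega\geq1+q$.

\begin{lemma}\label{mean}
Let $\xi\in\R^D$ and $q=|\xi|^2$. The mean value of $(1+|\xi+\tau|^2)^{-1}$ over the sphere $\{\tau\in\R^D:|\tau|^2=\kappa\}$ is at most $1/\Omega$.
\end{lemma}

\begin{proof}
The polynomial $\sigma^2-(1+q+\kappa)\sigma+\kappa q$ equals $-\kappa$ at $\sigma=1+q$. Its larger root $\sigma$ therefore satisfies $\sigma>1+q$ and $\rho:=\sqrt{\kappa q}/\sigma<1$. If $\theta$ is the angle between $\xi$ and $\tau$, then
\[
1+|\xi+\tau|^2=\sigma(1+\rho^2+2\rho\cos\theta).
\]
The mean value in question is thus $M(\rho)/\sigma$, where $M(\rho)$ is the mean of $|x|^{-2}$ over a sphere of radius $\rho$ centred at a unit vector. We regard $M$ as a smooth radial function on the unit ball of $\R^D$, with $M(0)=1$. From $\Delta|x|^{-2}=-2(D-4)|x|^{-4}$ and Jensen's inequality we get $\Delta M\leq-2(D-4)M^2$. Hence
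\[
\Delta\frac1M=-\frac{\Delta M}{M^2}+\frac{2|\nabla M|^2}{M^3}\geq2(D-4),
\]
and integration gives $1/M(\rho)\geq1+(1-4/D)\rho^2$. Since $\sigma+\kappa q/\sigma=1+q+\kappa$, we obtain
\[
\frac\sigma{M(\rho)}\geq1+q+\kappa-\frac{4\kappa q}{D\sigma}\geq\Omega .\qedhere
\]
\end{proof}

Observe that $p<(1+2/d)^2$ means $\ep<4(d+1)/d^2$, which implies $(d-1)\ep<4$.

\begin{lemma}\label{symbol}
Suppose that $p<(1+2/d)^2$. Let $\Theta$ and $\gamma$ be given by \eqref{defgamma}, and let
\[
\kappa=\frac{\ep^2D}\Theta,\qquad \beta=\ep\mu-\kappa .
\]
Then $\gamma<1$ and, for all $q\geq0$,
\begin{equation}\label{symb}
(\beta+h)^2<(\ep\beta-h)\big(\Omega-\gamma(1+q)\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $t=\ep(d+3)/4$, $e_1=\ep(2+t)$ and $e_2=e_1+\ep^2$. From the definitions,
\begin{gather*}
\Theta\beta=\ep(4+e_1),\qquad \Theta h=\frac{4\ep^2q}{1+q},\qquad \Theta(1-\gamma+\kappa)=4+e_1+e_2,\\
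\Theta(1-\gamma)=4p^2-2e_2=4+4\ep-\tfrac12(d-1)\ep^2>0 .
\end{gather*}
The right-hand side of \eqref{symb} minus the left-hand side equals
\[
(\ep\beta-h)\big((1-\gamma)(1+q)+\kappa\big)-\beta^2-(2+\ep)\beta h .
\]
Multiplied by $\Theta^2(1+q)/\ep^2$, this becomes
\[
(4+e_1)e_2-(8+e_1)e_2\,q+e_1(4p^2-2e_2)\,q^2 .
\]
The constant term is positive, so it suffices to show that the discriminant is negative. The discriminant is
\[
e_2\big[e_2(8+3e_1)^2-16p^2e_1(4+e_1)\big]=e_2\,\ep^2\,\Pi(t),
\]
where
\[
\Pi(t)=9\ep t^3+(32+22\ep-7\ep^2)t^2-(36\ep+28\ep^2)t-(64+88\ep+28\ep^2).
\]

If $d=2$, then $\ep<3$ and $t=5\ep/4$, whence
\[
\Pi(t)=-64-88\ep-23\ep^2-\tfrac58\ep^3+\tfrac{425}{64}\ep^4 .
\]
Divided by $\ep^4$, this expression is increasing in $\ep$. At $\ep=3$ it equals $-895/64$, so it is negative for $\ep<3$.

If $d\geq3$, then $\ep<9/5$ and $0<t<1+\ep$. For such $\ep$, the polynomial $\Pi$ is convex on $[0,\infty)$ and $\Pi(0)<0$. Moreover
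\[
\Pi(1+\ep)=\ep\Big(4\ep+7\ep^2+2\ep^3-29-\frac{32}\ep\Big)<\ep\,(42-29-17)<0 .
\]
Hence $\Pi(t)<0$ in this case too.
\end{proof}

\begin{proposition}\label{gap}
For every radial excited state, problem \eqref{pencil} has an eigenvalue in $(1,p)$ with an eigenfunction in $X$.
\end{proposition}

\begin{proof}
We suppose that there is no such eigenvalue, and distinguish two cases.

\smallskip\noindent$\bullet$\quad Let $p<(1+2/d)^2$. We consider $A$, $K$ and $L^\pm$ as operators on complex-valued functions on $\R^D$. By Lemma~\ref{shift}, $K$ has no spectrum in $(1/p,1)$, so that $(1-pK)(1-K)\geq0$. Since $pL^-=L^++\ep A$, this means that
\begin{equation}\label{positive}
\ps{A^{-1}L^+f,L^+f}+\ep\ps{L^+f,f}\geq0\qquad\text{for all }f\in H^1(\R^D).
\end{equation}
Let $z$ be given by Lemma~\ref{wronskian}. We put $u=Uz$ and
\[
g=pVz=(A+\ep\mu)z+\ep u\in L^2(\R^D).
\]
For $\tau\in\R^D$, let $A_\tau$ be the Fourier multiplier with symbol $1+|\xi+\tau|^2$. Then $L^+(e^{i\tau\cdot x}z)=e^{i\tau\cdot x}(A_\tau z-g)$, and \eqref{positive} with $f=e^{i\tau\cdot x}z$ reads
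\[
p\ps{A_\tau z,z}-(p+1)\ps{g,z}+\ps{A_\tau^{-1}g,g}\geq0 .
\]
We average over $|\tau|^2=\kappa$, with $\kappa$ as in Lemma~\ref{symbol}. With $q=|\xi|^2$, the mean of $1+|\xi+\tau|^2$ is $\Omega+h$. Lemma~\ref{mean} then gives
\[
0\leq\int_{\R^D}\Big(p(\Omega+h)|\hat z|^2-(p+1)\Re\big(\hat g\,\overline{\hat z}\big)+\frac{|\hat g|^2}\Omega\Big)\diff\xi .
\]
Substituting $\hat g=\Omega\hat z+(\beta+h)\hat z+\ep\hat u$, we obtain
\begin{equation}\label{averaged}
0\leq\int_{\R^D}\Big((h-\ep\beta)|\hat z|^2+\frac{|(\beta+h)\hat z+\ep\hat u|^2}\Omega\Big)\diff\xi-\ep^2\ps{u,z}.
\end{equation}
Since $\Omega>\gamma(1+q)$, the Cauchy--Schwarz inequality yields
\[
\frac{|(\beta+h)\hat z+\ep\hat u|^2}\Omega\leq\frac{(\beta+h)^2|\hat z|^2}{\Omega-\gamma(1+q)}+\frac{\ep^2|\hat u|^2}{\gamma(1+q)} .
\]
By Corollary~\ref{formU}, the integral of the last term is at most $\ep^2\ps{u,z}$. Thus \eqref{averaged} implies
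\[
0\leq\int_{\R^D}\Big(h-\ep\beta+\frac{(\beta+h)^2}{\Omega-\gamma(1+q)}\Big)|\hat z|^2\diff\xi .
\]
The bracket is everywhere negative by Lemma~\ref{symbol}, and $z\neq0$. This is a contradiction.

\smallskip\noindent$\bullet$\quad Let $p\geq(1+2/d)^2$. Denote by $\lambda_\ell$ the lowest eigenvalue of \eqref{sector}. It is simple and has a positive eigenfunction. Also $\lambda_\ell\to\infty$ as $\ell\to\infty$, because $r^2V$ is bounded. For $\ell=1$, the function $r^{(d-1)/2}\f'$ is an eigenfunction with eigenvalue $p$, and it changes sign. Hence $\lambda_1<p$, and so $\lambda_1\leq1$ by our assumption.

Let $\ell\geq1$ be the largest index with $\lambda_\ell\leq1$, and let $g$ be the corresponding eigenfunction. By Hardy's inequality, the quadratic form of the left-hand side of \eqref{sector} at $g$ is strictly larger than $\nu_\ell^2\int g^2r^{-2}\diff r$. Passing from $\ell$ to $\ell+1$ adds $(2\nu_\ell+1)\int g^2r^{-2}\diff r$ to this form. Since $\nu_\ell\geq d/2$, it follows that
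\[
1<\lambda_{\ell+1}<\Big(1+\frac1{\nu_\ell}\Big)^2\lambda_\ell\leq\Big(1+\frac2d\Big)^2\leq p,
\]
which is again a contradiction.
\end{proof}

\begin{corollary}\label{compact}
For every $M>0$ there is $\delta>0$ such that $n_\delta(\f)\geq1$ for all radial excited states with $\nr{\f}_{L^2}\leq M$.
\end{corollary}

\begin{proof}
Otherwise there are such states $\f_j$ with $n_{1/j}(\f_j)=0$. They are bounded in $H^1$ by \eqref{poho}. By the compactness of the radial Sobolev embedding \cite{Strauss}, a subsequence converges in $L^{p+1}$ to a radial function $\f\in H^1$ which solves the equation in \eqref{stat}. The positive and negative parts of $\f_j$ satisfy $\Vert\f_j^\pm\Vert_{H^1}^2=\Vert\f_j^\pm\Vert_{L^{p+1}}^{p+1}$, hence $\Vert\f_j^\pm\Vert_{L^{p+1}}\geq c$. So $\f$ is an excited state. Since $|\f_j|^{p-1}\to|\f|^{p-1}$ in $L^{(p+1)/(p-1)}$, the corresponding operators $K$ converge in norm on $X$. By Proposition~\ref{gap}, the limit has an eigenvalue in $(1/p,1)$. Thus $n_{1/j}(\f_j)\geq1$ for large $j$ in the subsequence, a contradiction.
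\end{proof}

\subsection{States with many nodes}

We now describe $\f$ by means of its radial energy
\[
\Hc=\frac12\f'^2-\frac12\f^2+\frac1{p+1}|\f|^{p+1},\qquad \Hc'=-\frac{d-1}r\,\f'^2 .
\]
This function decreases to $0$. Wherever $\Hc\leq1$ we have $|\f|+|\f'|\leq C$. If moreover $r$ is large, then $\f$ is locally close to a solution of
\begin{equation}\label{auto}
\Phi''=\Phi-|\Phi|^{p-1}\Phi .
\end{equation}

\begin{lemma}\label{mass}
There are $\eta\in(0,1)$ and $R_0\geq1$, depending only on $d$ and $p$, such that every radial solution satisfies
\[
\nr{\f}_{L^2}^2\leq C\max(R,R_0)^d,\qquad\text{where }R=R(\f):=\inf\{r\geq0:\Hc(r)\leq\eta\}.
\]
\end{lemma}

\begin{proof}
We claim that $\eta$ and $R_0$ can be chosen so that
\begin{equation}\label{local}
5\,\Hc(\rho)\leq\frac18\int_\rho^{\rho+5}\f'^2\diff r\qquad\text{whenever }\rho\geq R_0\text{ and }\Hc(\rho)\leq\eta .
\end{equation}
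If not, \eqref{local} fails along a sequence of solutions $\f_j$ and of points $\rho_j\to\infty$ at which the energy tends to $0$. A subsequence of $\f_j(\rho_j+\cdot)$ converges in $C^1([0,5])$ to a solution of \eqref{auto} with zero energy and zero derivative, hence to $0$. Divide $\f_j(\rho_j+\cdot)$ by the Euclidean norm of its Cauchy data at $0$. A further subsequence then converges in $C^1$ to a non-zero solution $v=c_+e^{x-5/2}+c_-e^{5/2-x}$ of $v''=v$, and
\[
5(c_+^2+c_-^2)\geq\frac52(v'^2-v^2)\geq\frac18\int_0^5v'^2\diff x\geq\frac{\sinh5-5}8\,(c_+^2+c_-^2).
\]
This is false, since $\sinh5>45$. The claim is proved.

We increase $R_0$ so that $(1+5/R_0)^{d-1}\leq2$, and put $R_1=\max(R,R_0)$. Summing \eqref{local} over consecutive intervals gives
\[
\int_{R_1}^\infty\Hc\,r^{d-1}\diff r\leq\frac14\int_{R_1}^\infty\f'^2r^{d-1}\diff r .
\]
Integrating the identity $(r^d\Hc)'=r^{d-1}\big(d\Hc-(d-1)\f'^2\big)$ over $(R_1,\infty)$, we deduce that
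\[
\Big(d-1-\frac d4\Big)\int_{R_1}^\infty\f'^2r^{d-1}\diff r\leq R_1^d\,\Hc(R_1)\leq R_1^d .
\]
On $(0,R_1)$ we use the Pohozaev identity
\[
\big(2r^d\Hc+(d-2)r^{d-1}\f\f'\big)'=r^{d-1}\Big[\Big(\frac{2d}{p+1}-d+2\Big)|\f|^{p+1}-2\f^2\Big].
\]
By \eqref{range}, the square bracket is at least $c|\f|^{p+1}-C$. Hence $\int_0^{R_1}|\f|^{p+1}r^{d-1}\diff r\leq CR_1^d$. Multiplying \eqref{stat} by $\f$ and integrating over the ball of radius $R_1$, we get the same bound for $\int_0^{R_1}\f'^2r^{d-1}\diff r$. Thus $\nr{\nabla\f}_{L^2}^2\leq CR_1^d$, and \eqref{poho} completes the proof.
\end{proof}

\begin{proposition}\label{many}
There are $\delta>0$ and $R_*\geq R_0$, depending only on $d$ and $p$, such that every radial solution with $R\geq R_*$ has at least $cR$ nodes and satisfies $n_\delta(\f)\geq cR^d$.
\end{proposition}

\begin{proof}
We have $\Hc(R)=\eta$ and $|\Hc'|\leq C/r$ for $r\geq R$. Hence $\eta/2\leq\Hc\leq\eta$ on an interval $J=[R,(1+c_1)R]$, with $c_1>0$ depending only on $d$ and $p$. Let $B$ be a large constant, to be fixed below. For large $R$, the interval $J$ contains at least $c_1R/(4B)$ disjoint intervals $I=[\rho-B,\rho+B]$.

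\smallskip\noindent$\bullet$\quad Fix such an interval, and let $\Phi$ be the solution of \eqref{auto} with the same Cauchy data as $\f$ at $\rho$. Its energy lies in $[\eta/2,\eta]$. So $\Phi$ is periodic, it is odd about each of its zeros, and these are equally spaced. The spacing and $\nr{\Phi}_{L^\infty}$ lie between $c$ and $C$. By Gronwall's lemma, $\sup_I|\f-\Phi|\to0$ as $R\to\infty$, uniformly for fixed $B$. In particular, if $B$ and then $R$ are large, $\f$ has a node in each $I$.

Let $\ell\geq1$ be such that
\begin{equation}\label{ell}
\theta:=\frac{\nu_\ell^2-1/4}{\rho^2}\in\Big[\frac\ep8,\frac\ep2\Big].
\end{equation}
Let $(\lambda,f)$ be the first Dirichlet eigenpair of
\[
-f''+(1+\theta)f=\lambda|\Phi|^{p-1}f
\]
between two consecutive zeros of $\Phi$. For $\theta=0$, the first eigenpair would be $(1,|\Phi|)$. The Rayleigh quotient therefore gives
\[
1+\theta\nr{\Phi}_{L^\infty}^{1-p}\leq\lambda\leq1+\theta .
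\]
Hence $\lambda\in[1+2\delta,p-2\delta]$ for some $\delta>0$ depending only on $d$ and $p$. By odd reflections, $f$ extends to a periodic solution on $\R$, and over each period $\int f'^2\leq C\int f^2$.

Take $\chi\in C_0^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and a spherical harmonic $Y$ of degree $\ell$. We set
\[
g(x)=r^{-(d-1)/2}\chi\Big(\frac{r-\rho}B\Big)f(r)\,Y\Big(\frac xr\Big)\in X .
\]
On $I$, the differences $(\nu_\ell^2-1/4)r^{-2}-\theta$ and $V-|\Phi|^{p-1}$ tend to $0$ uniformly as $R\to\infty$. The terms containing derivatives of $\chi$ carry a factor $1/B$. In view of \eqref{sector}, given $\delta'>0$, we can thus fix $B$ and then $R_*$ so that
\begin{equation}\label{quasi}
\nr{(A-\lambda V)g}_{L^2}\leq\delta'\nr{g}_{L^2}\qquad\text{for }R\geq R_* .
\end{equation}

\smallskip\noindent$\bullet$\quad We now let $I$ vary, let $\ell$ run through \eqref{ell}, and let $Y$ run through an orthonormal basis of the harmonics of degree $\ell$. For each $I$ there are at least $cR$ values of $\ell$, all comparable to $R$, and each contributes at least $cR^{d-2}$ harmonics. We obtain at least $cR^d/B$ pairs $(\lambda_i,g_i)$. Two different functions $g_i$ have disjoint supports or orthogonal angular parts. Hence the $g_i$ are orthogonal in $L^2$ and in $H^1$, and the errors $(A-\lambda_iV)g_i$ are orthogonal in $L^2$. We have
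\[
Kg_i=\lambda_i^{-1}g_i-\lambda_i^{-1}A^{-1}(A-\lambda_iV)g_i,
\]
and $A^{-1}:L^2\to H^1$ has norm at most $1$. Write $[\frac1{p-2\delta},\frac1{1+2\delta}]=[\sigma-\sigma',\sigma+\sigma']$. By \eqref{quasi}, every $g$ in the span of the $g_i$ satisfies
\[
\nr{(K-\sigma)g}_{H^1}\leq(\sigma'+\delta')\nr{g}_{H^1}.
\]
By the spectral theorem, the restriction of $K$ to $X$ has at least $cR^d/B$ eigenvalues within distance $\sigma'+\delta'$ of $\sigma$. For $\delta'$ small enough in terms of $\delta$ and $p$, they all belong to $[\frac1{p-\delta},\frac1{1+\delta}]$.
\end{proof}

\begin{lemma}\label{nodes}
A radial solution with $k\geq1$ nodes satisfies $ck^d\leq\nr{\f}_{L^2}^2\leq Ck^d$.
\end{lemma}

\begin{proof}
By Proposition~\ref{many}, $\max(R,R_0)\leq Ck$. The upper bound then follows from Lemma~\ref{mass}.

For the lower bound, let $S=\int_0^\infty|\f|^{p+1}r^{d-1}\diff r$. By \eqref{poho}, it suffices to show that $k\leq CS^{1/d}$. Let $I\subset[\rho,2\rho]$ be an interval between two consecutive nodes, and put $l=\min(1,|I|)$. Multiplying \eqref{stat} by $\f$, we have
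\[
S_I:=\int_I|\f|^{p+1}r^{d-1}\diff r=\int_I(\f'^2+\f^2)r^{d-1}\diff r .
\]
As $\f$ vanishes at the ends of $I$, this gives $\int_I\f^2\diff r\leq l^2\rho^{1-d}S_I$ and $\sup_I\f^2\leq l\rho^{1-d}S_I$. Hence $S_I\leq Cl^2S_I(l\rho^{1-d}S_I)^{\ep/2}$, that is,
\[
S_I\geq c\rho^{d-1}l^{-1-4/\ep}.
\]
If $[\rho,2\rho]$ contains $j\geq1$ such intervals, then at least half of them have length at most $2\rho/j$. It follows that $S\geq cj\rho^{d-1}\max(1,j/\rho)^{1+4/\ep}$. With $\rho_*=S^{1/d}$, we obtain
\[
j\leq C\rho_*\min\Big\{\Big(\frac{\rho_*}\rho\Big)^{d-1},\Big(\frac\rho{\rho_*}\Big)^{1-\frac{d\ep}{2\ep+4}}\Big\}.
\]
Both exponents are positive by \eqref{range}. The sum of these bounds over all dyadic $\rho$ is therefore at most $C\rho_*$.

Each interval $[\rho,2\rho]$ contains at most $j+1$ nodes, so it remains to count the dyadic intervals between the first node $r_1$ and the last node $r_k$. Beyond $r_k$, the function $|\f|$ has a maximum, at which $|\f|\geq1$. Since $r^{d-1}\f^2\leq2\int_r^\infty|\f\f'|\rho^{d-1}\diff\rho\leq S$, we get $r_k^{d-1}\leq S$. On the ball of radius $r_1$, the equation and the Sobolev inequality give
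\[
\nr{\f}_{L^{p+1}}^2\leq Cr_1^{\frac{2d}{p+1}-d+2}\nr{\nabla\f}_{L^2}^2\leq Cr_1^{\frac{2d}{p+1}-d+2}\nr{\f}_{L^{p+1}}^{p+1},
\]
whence $r_1\geq cS^{-C}$. There are thus at most $C\log(2+S)$ such intervals. As $S\geq c$, this is at most $CS^{1/d}$.
\end{proof}

\subsection{Instability index}

Putting the preceding results together, we obtain our main theorem.

\begin{theorem}\label{main}
Assume \eqref{range}. Consider either \eqref{nls} with $\omega=1$, or \eqref{kg} with $m^2-\omega^2=1$. There are constants $c,C>0$, depending only on $d$ and $p$, and $s_0>0$, depending only on $d$, $p$ and $\omega$, such that every radial solution $\f$ of \eqref{stat} with $k\geq1$ nodes satisfies
\[
c\,k^d\leq\Nnr(\f,s_0)\leq\Nc(\f)\leq C\,k^d .
\]
In particular, $e^{i\omega t}\f$ is linearly unstable, through a non-radial mode with a real growth rate $s\geq s_0$.
\end{theorem}

\begin{proof}
If $R(\f)\geq R_*$, then Proposition~\ref{many} and Lemma~\ref{mass} give $n_\delta(\f)\geq c\nr{\f}_{L^2}^2$. If $R(\f)<R_*$, then $\nr{\f}_{L^2}\leq C$ by Lemma~\ref{mass}. After decreasing $\delta$ and $c$, the same inequality follows from Corollary~\ref{compact}. By Propositions~\ref{lower} and~\ref{upper},
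\[
c\nr{\f}_{L^2}^2\leq\Nnr(\f,s_0)\leq\Nc(\f)\leq C\nr{\f}_{L^2}^2,
\]
and Lemma~\ref{nodes} concludes the proof.
\end{proof}

\begin{theorem}\label{orbital}
Assume \eqref{range}, and let $\f$ be a radial solution of \eqref{stat}. The standing wave $e^{it}\f$ of \eqref{nls} is orbitally stable if and only if $\f$ is the ground state, up to a constant phase, and $p<1+4/d$.
\end{theorem}

\begin{proof}
If the real profile $\f$ has no node, then $\f=\pm Q$ by \cite{Kwong}, and the statement is contained in \cite{CL,BC,Weinstein}. Otherwise, the generator of \eqref{lin-nls} has a positive eigenvalue by Theorem~\ref{main}. The main theorem of \cite{GO} states that, under \eqref{range}, a standing wave of \eqref{nls} whose linearization has an eigenvalue with positive real part is orbitally unstable. This completes the proof.
\end{proof}

\begin{remark}
By scaling, Theorem~\ref{main} applies to every frequency $\omega>0$ for \eqref{nls} and $|\omega|<m$ for \eqref{kg}, with the same $c$ and $C$. Scaling also shows that the slope of the charge with respect to $\omega$ has the same sign for all profiles. When $p<1+4/d$, and $|\omega|$ is close to $m$ in the case of \eqref{kg}, the excited states thus satisfy the slope condition which makes the ground state stable. As in the linearly unstable regime of \cite{CGOR}, the instability comes from the count of negative directions outside the radial class.
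\end{remark}

\begin{remark}
The radial symmetry of $\f$ is essential in Lemma~\ref{wronskian}. Our results say nothing about non-radial excited states or vortices. For \eqref{kg}, we have only proved linear instability.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BC} H. Berestycki and T. Cazenave, Instabilit\'e des \'etats stationnaires dans les \'equations de Schr\"odinger et de Klein--Gordon non lin\'eaires, \emph{C. R. Acad. Sci. Paris S\'er. I} 293 (1981), 489--492.

\bibitem{BL} H. Berestycki and P.-L. Lions, Nonlinear scalar field equations I, II, \emph{Arch. Rational Mech. Anal.} 82 (1983), 313--375.

\bibitem{CL} T. Cazenave and P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, \emph{Comm. Math. Phys.} 85 (1982), 549--561.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, Spectra of linearized operators for NLS solitary waves, \emph{SIAM J. Math. Anal.} 39 (2007), 1070--1111.

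\bibitem{CLC} R. C\^ote and S. Le~Coz, High-speed excited multi-solitons in nonlinear Schr\"odinger equations, \emph{J. Math. Pures Appl.} 96 (2011), 135--166.

\bibitem{CGOR} E. Csobo, F. Genoud, M. Ohta and J. Royer, Stability of standing waves for a nonlinear Klein--Gordon equation with delta potentials, arXiv:1810.04874.

\bibitem{GO} V. Georgiev and M. Ohta, Nonlinear instability of linearly unstable standing waves for nonlinear Schr\"odinger equations, \emph{J. Math. Soc. Japan} 64 (2012), 533--548.

\bibitem{G88} M. Grillakis, Linearized instability for nonlinear Schr\"odinger and Klein--Gordon equations, \emph{Comm. Pure Appl. Math.} 41 (1988), 747--774.

\bibitem{G90} M. Grillakis, Analysis of the linearization around a critical point of an infinite-dimensional Hamiltonian system, \emph{Comm. Pure Appl. Math.} 43 (1990), 299--333.

\bibitem{GSS2} M. Grillakis, J. Shatah and W. Strauss, Stability theory of solitary waves in the presence of symmetry II, \emph{J. Funct. Anal.} 94 (1990), 308--348.

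\bibitem{HS} E. M. Harrell and J. Stubbe, On trace identities and universal eigenvalue estimates for some partial differential operators, \emph{Trans. Amer. Math. Soc.} 349 (1997), 1797--1809.

\bibitem{Jones} C. K. R. T. Jones, An instability mechanism for radially symmetric standing waves of a nonlinear Schr\"odinger equation, \emph{J. Differential Equations} 71 (1988), 34--62.

\bibitem{JK} C. K. R. T. Jones and T. K\"upper, On the infinitely many solutions of a semilinear elliptic equation, \emph{SIAM J. Math. Anal.} 17 (1986), 803--835.

\bibitem{KPS} P. G. Kevrekidis, D. E. Pelinovsky and A. Saxena, When linear stability does not exclude nonlinear instability, \emph{Phys. Rev. Lett.} 114 (2015), 214101.

\bibitem{Kwong} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, \emph{Arch. Rational Mech. Anal.} 105 (1989), 243--266.

\bibitem{LT} E. H. Lieb and W. Thirring, Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities, in \emph{Studies in Mathematical Physics}, Princeton University Press, 1976, 269--303.

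\bibitem{Miz} T. Mizumachi, Instability of vortex solitons for 2D focusing NLS, \emph{Adv. Differential Equations} 12 (2007), 241--264.

\bibitem{PPW} L. E. Payne, G. P\'olya and H. F. Weinberger, On the ratio of consecutive eigenvalues, \emph{J. Math. and Phys.} 35 (1956), 289--298.

\bibitem{Shatah} J. Shatah, Stable standing waves of nonlinear Klein--Gordon equations, \emph{Comm. Math. Phys.} 91 (1983), 313--327.

\bibitem{SS} J. Shatah and W. Strauss, Instability of nonlinear bound states, \emph{Comm. Math. Phys.} 100 (1985), 173--190.

\bibitem{SW} N. Shioji and K. Watanabe, A generalized Poho\v zaev identity and uniqueness of positive radial solutions of $\Delta u+g(r)u+h(r)u^p=0$, \emph{J. Differential Equations} 255 (2013), 4448--4475.

\bibitem{Strauss} W. Strauss, Existence of solitary waves in higher dimensions, \emph{Comm. Math. Phys.} 55 (1977), 149--162.

\bibitem{Tang} M. Tang, Uniqueness of bound states to $\Delta u-u+|u|^{p-1}u=0$ in $\R^n$, $n\geq3$, \emph{Invent. Math.}

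\bibitem{Weinstein} M. I. Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, \emph{Comm. Math. Phys.} 87 (1983), 567--576.

\bibitem{ZR} V. E. Zakharov and A. M. Rubenchik, Instability of waveguides and solitons in nonlinear media, \emph{Sov. Phys. JETP} 38 (1974), 494--500.

\end{thebibliography}

\end{document}
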